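\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\de}{\partial}
\newcommand{\dm}{\,d\mathfrak m}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1.}}

\title[Partial analyticity of the free boundary]{On the partial analyticity of the free boundary of the lower dimensional obstacle problem}
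\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a partial regularity theorem, with sharp dimension bound, for the lower dimensional obstacle problem in $\R^{n+1}$ with zero obstacle and weight $|x_{n+1}|^{1-2s}$, for every $s\in(0,1)$. Outside a relatively closed set of Hausdorff dimension at most $n-2$,
\begin{itemize}
\item[(i)] the free boundary is a real analytic manifold of dimension $n-1$,
\item[(ii)] the frequency is locally constant and the blow-ups are unique,
\item[(iii)] the frequencies $2m+2s$ do not occur.
\end{itemize}
\end{abstract}
\maketitle

\section{Introduction}

A solution of the thin obstacle problem can leave the obstacle at an arbitrarily high order, and it can do so along its whole free boundary. For this reason the classical theory of regular points does not yield a partial regularity theorem. Focardi and Spadaro \cite{FS} proved that the free boundary is rectifiable and has locally finite measure, and later work has improved the manifolds by which it can be covered. Such results leave room for Cantor sets of positive measure, or for infinitely many sheets accumulating on a set of positive measure.

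We show that this behaviour is confined to a closed set of codimension two in the thin space. Everywhere else the free boundary is an analytic hypersurface. The result is new also for the Signorini problem.

\subsection{The setting}
Let $n\ge2$, $a\in(-1,1)$ and $s:=(1-a)/2$. We write $X=(X',z)\in\R^n\times\R$ and $L_a:=\Div(|z|^a\nabla\,\cdot\,)$. A \emph{solution} in the ball $B_R\subset\R^{n+1}$ is a function $u\in H^1(B_R,|z|^adX)$, even in $z$, such that
\begin{equation}\label{e:pb}
u\ge0\ \text{ on }\{z=0\},\qquad L_au\le0\ \text{ in }B_R,\qquad L_au=0\ \text{ in }B_R\setminus\Lambda(u),
\end{equation}
where $\Lambda(u):=\{z=0,\ u=0\}$. Equivalently, $u$ minimizes $\int|z|^a|\nabla u|^2$ for its boundary values under the sign constraint. The \emph{free boundary} $\Gamma(u)$ is the relative boundary of $\Lambda(u)$ in $B_R\cap\{z=0\}$. The \emph{frequency} at a point $X_0$ of the thin space is
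\[
\lambda(X_0):=\lim_{r\downarrow0}\frac{r\int_{B_r(X_0)}|z|^a|\nabla u|^2}{\int_{\de B_r(X_0)}|z|^au^2}.
\]
It is the homogeneity of the blow-ups at $X_0$, that is, of the limits of the $L^2$-normalized rescalings of $u$. We put $\Gamma_\lambda(u):=\{X_0\in\Gamma(u):\lambda(X_0)=\lambda\}$. The letter $m$ denotes a positive integer.

\subsection{A brief account of earlier work}\hfill

\smallskip\noindent{\bf A. The lowest frequency.}
On $\Gamma(u)$ the frequency is at least $1+s$. The set $\Gamma_{1+s}(u)$ is relatively open \cite{ACS,CSS} and is an analytic manifold \cite{KPS,KRS}. It can be empty even when $\Gamma(u)$ is a hyperplane.

\smallskip\noindent{\bf B. Measure and rectifiability.}
By \cite{FS}, $\Gamma(u)$ has locally finite $(n-1)$-dimensional Minkowski content and is $\cH^{n-1}$-rectifiable. Outside a set of dimension at most $n-2$ the frequency has one of the forms $2m$, $2m-1+s$, $2m+2s$. See also \cite{KW} for $a=0$, and \cite{CSV} on the uniqueness of blow-ups almost everywhere. Other frequencies do occur \cite{FrSa}.

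\smallskip\noindent{\bf C. Coverings by manifolds.}
The sets $\Gamma_{2m}(u)$ are covered by countably many $C^1$ manifolds \cite{GP,GR}, and by $C^2$ manifolds up to a set of dimension $n-2$ \cite{FJ}. The closest result to ours is due to Franceschini and Serra \cite{FrSe}: for $a=0$, the whole free boundary is covered by countably many $C^{1,1}$ manifolds up to a set of dimension $n-2$. They ask whether the free boundary is smooth outside a lower dimensional set, and whether the good points of frequency $\frac72,\frac{11}2,\dots$ form an open set or can form a Cantor set. A parallel question for $\mathbb Z_2$-harmonic spinors is raised in \cite[Remark 1.3]{LPZ}. Analyticity of branch sets is studied in \cite{Kr} under the assumption that the frequency is locally constant.

\smallskip\noindent{\bf D. The frequencies $2m+2s$.}
It was conjectured in \cite{FS} that these never occur on $\Gamma(u)$. Fern\'andez-Real \cite{FR} has recently constructed a free boundary point of frequency $3$ for $a=0$, $n=2$. To our knowledge it was open whether such points can have positive $\cH^{n-1}$ measure.

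\subsection{The main results}
We call $X_0\in\Gamma(u)$ an \emph{analytic point} if, in a neighbourhood of $X_0$, the free boundary is a real analytic $(n-1)$-dimensional submanifold, the frequency is a constant $\lambda$ on it, and one of the following holds:
\begin{itemize}
\item[(I)] $\lambda=2m$, $\Lambda(u)=\Gamma(u)$ and $L_au=0$;
\item[(II)] $\lambda=2m-1+s$ and $\Lambda(u)$ is one of the two closed sides of $\Gamma(u)$.
\end{itemize}
We denote by $\Sigma(u)$ the set of the remaining free boundary points. It is relatively closed.

\begin{theorem}\label{t:main}
Let $n\ge2$, $a\in(-1,1)$, and let $u$ be a solution in $B_1$. Then $\dim_{\cH}\Sigma(u)\le n-2$.
\end{theorem}

\begin{corollary}\label{c:main}
The free boundary points with a frequency of the form $2m+2s$ make up a set of dimension at most $n-2$. The blow-up is unique at every point of $\Gamma(u)\setminus\Sigma(u)$.
\end{corollary}

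Theorem \ref{t:main} comes from a pointwise criterion. We say that $E\subset\R^n$ is \emph{thick} at $X_0\in E$ if there are $\gamma>n-2$ and $c_0>0$ such that the integers $k\ge0$ with
\begin{equation}\label{e:good}
\cH^\gamma_\infty\big(E\cap B_{2^{-k-2}}(X_0)\big)\ge c_0\,2^{-k\gamma}
\end{equation}
have positive lower density. Here $\cH^\gamma_\infty$ is the Hausdorff content.

\begin{theorem}\label{t:crit}
Let $u$ be a solution in $B_1$. If $\Gamma_\lambda(u)$ is thick at $X_0\in\Gamma_\lambda(u)$, then $X_0$ is an analytic point.
\end{theorem}

\subsection{Remarks on the results}
\subsubsection{Sharpness}
The even $L_a$-harmonic polynomial with trace $X_1^2X_2^2$ is a solution whose free boundary consists of two crossing hyperplanes. Hence the bound $n-2$ in Theorem \ref{t:main} is attained. For $a=0$ the bound in Corollary \ref{c:main} is attained as well, by adding dummy variables to the example of \cite{FR}. We do not obtain an estimate of $\cH^{n-2}(\Sigma(u))$.

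\subsubsection{Other obstacles}
An analytic obstacle is reduced to zero by subtracting its local even $L_a$-harmonic extension \cite{GR}. Thus the results hold for analytic obstacles and, through \cite{CS}, for the corresponding obstacle problem for $(-\Delta)^s$. They fail for smooth obstacles: $u=0$ is a solution for every nonpositive obstacle, and the zero set of the latter is an arbitrary closed set.

\subsection{About the proofs}
Near a point with a two-dimensional blow-up, the free boundary may split into several sheets close to a central hypersurface. We approximate this hypersurface by analytic graphs and measure the splitting by holomorphic functions $f_j$ on shrinking complex domains. The construction is a Newton scheme in the manner of Kolmogorov, Arnold and Moser, and the graphs play the role of Almgren's center manifold. Thickness makes the $f_j$ decay faster than every power of the radius. A three circles argument then shows that the domains cannot shrink to a point, so that there is no splitting in a whole neighbourhood. This argument needs nearly sharp constants. We therefore work on a small perturbation of the Lie ball, the natural domain of holomorphy of harmonic functions \cite{Sic}, and we reach it by a variant of complex scaling \cite{AC}.

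For the frequencies $2m$ the measure $L_au$ is not a higher order error when $a\le0$. We control it through its sign, as in Pringsheim's theorem on power series with positive coefficients. The contour estimate used there is modelled on \cite{FO}.

Several other ideas are borrowed. The count of good scales follows \cite{FRS,FrSe}, and the nonlinear gain in Lemma \ref{l:conf} is akin to one in \cite{FrSe}. Lemma \ref{l:HS} is a version of the non-concentration estimates of \cite{Sim,KW}. Approximation to all orders by powers of polynomials was used in \cite{FZ} for the classical obstacle problem. The limit problem in Lemma \ref{l:drop} for $a<0$ is the very thin obstacle problem of \cite{FJ}.

\subsection{Plan of the paper}
Section \ref{s:prel} contains the real variable estimates. The extension lemma is proved in \S\,\ref{s:ext} and the three circles argument in \S\,\ref{s:tower}. We treat the frequencies $2m-1+s$ and $2m+2s$ in \S\,\ref{s:slit}, and the frequencies $2m$ in \S\,\ref{s:even}. The main results are deduced in \S\,\ref{s:dim}.

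\section{Preliminaries}\label{s:prel}

\subsection{Notation and known results}
We put $d:=n-1$, $p:=n-2s$, $d\mathfrak m:=|z|^adX$, and we write $X=(y,x)=(y,t,z)\in\R^d\times\R\times\R$. The disc of radius $\ell$ in the $x$-plane is $D_\ell$. Harmonic means $L_a$-harmonic and even in $z$. All Lebesgue and Sobolev norms and all means carry the weight $|z|^a$, and $\langle h\rangle_{X_0,\rho}$ is the quadratic mean of $h$ on $B_\rho(X_0)$. For $w\in\C^d$ we set $w^2:=\sum w_i^2$. A holomorphic function is \emph{real} if it is real at real points.

We use the following facts.
\begin{itemize}
\item[(P1)] If $u$ is a solution, $\nabla_{X'}u$ and $|z|^a\de_zu$ are continuous up to the thin space from each side \cite{CSS}. The difference $h$ of two solutions satisfies $hL_ah\ge0$, and $|h|$ is subharmonic. Hence $h$ obeys Caccioppoli's inequality and the local maximum estimate \cite{FKS}.
\item[(P2)] There is $\alpha_0\in(0,\frac12)$ with the following property. Let $h\ge0$ be subharmonic in $B_R(X_0)$, with $X_0\in\{z=0\}$. Suppose that for each $\rho\in(\rho_0,R)$ it vanishes on a thin ball of radius $\rho/8$ inside $B_{\rho/2}(X_0)$. Then $\sup_{B_{\rho_0}(X_0)}h\le C(\rho_0/R)^{\alpha_0}\sup h$. This is the oscillation estimate of \cite{FKS}, thin balls having positive capacity.
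\item[(P3)] For $Y\in\{z=0\}$, the function $|X-Y|^{-p}$ is a positive multiple of the fundamental solution of $-L_a$ \cite{CS}. By Green's representation, the trace of a harmonic function $h$ in $B_\rho$ extends holomorphically to the ball of radius $\rho/4$ of $\C^n$, where it is bounded by $C$ times the mean of $|h|$. Moreover $h$ is an orthogonal sum of homogeneous harmonic polynomials (cf.\ \cite{CSS}).
\item[(P4)] At a point $X_0$ of frequency $\lambda$ one has $u=O(|X-X_0|^\lambda)$. The frequency is upper semicontinuous, jointly in the point and the solution. The points of frequency at least $\lambda$ of a $\lambda$-homogeneous solution form its subspace of invariance \cite[\S\,2 and Lemma 5.2]{FS}.
\item[(P5)] Outside a set of dimension at most $n-2$, the frequency on $\Gamma(u)$ has one of the forms $2m$, $2m-1+s$, $2m+2s$. If $u\not\equiv0$, the \emph{nodal set} of thin points where $u$, $\nabla_{X'}u$ and $|z|^a\de_zu$ vanish has dimension at most $n-1$; this holds for $n=1$ too \cite[Theorem 1.3 and \S\,8.1]{FS}.
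\item[(P6)] If $0\in\Gamma_{2m}(u)$, then $r^{-2m}u(r\,\cdot)$ converges as $r\downarrow0$ to a nonzero $2m$-homogeneous harmonic polynomial \cite{GP,GR}.
\end{itemize}

\subsection{Two-dimensional solutions}
By \cite[Lemma 5.3]{FS}, a blow-up at a free boundary point with $n-1$ directions of invariance equals, up to an isometry of $\R^n$ and a positive factor, a function $\psi(x)$ determined by its degree
\[
\lambda=q+\sigma,\qquad(q,\sigma)\in\{(2m,0),\ (2m-1,s),\ (2m,2s)\}.
\]
Until \S\,\ref{s:dim} we fix such a pair with $q\ge2$. Constants may depend on $n,a,q$.

\smallskip\noindent\emph{The case $\sigma\ne0$.} The contact set of $\psi$ is $Z:=\{z=0,\ t\le0\}$ if $\sigma=s$, and $Z:=\{z=0\}$ if $\sigma=2s$. We regard $Z$ as a subset of $\R^2$ or of $\R^{n+1}$. Near each point of $Z$ with $t\neq0$ one has $\psi\le-c|z|^{2s}$. The homogeneous functions of $x$ which vanish on $Z$ and are harmonic elsewhere are
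\[
\psi_i=|x|^i\,\psi_0\,J_i(t/|x|)\quad(i\ge0),\qquad\psi_0=(|x|+t)^s\ \text{ or }\ \psi_0=|z|^{2s},
\]
where $J_i$ is a Jacobi polynomial of degree $i$ (cf.\ \cite[Proposition A.1]{FS}). They form a complete orthogonal system of even functions on each circle. On each disc they are orthogonal in $L^2$ and for the Dirichlet form. We normalize them so that $\psi_q=\psi$ and $\psi_{q-1}=\de_t\psi$.

\smallskip\noindent\emph{The case $\sigma=0$.} A polynomial $f(X')$ is the trace of a unique harmonic polynomial
\[
\Ext f=\sum_{k\ge0}\frac{(-1)^kz^{2k}\Delta^kf}{4^k\,k!\,(1-s)_k}.
\]
We set $\|f\|_*:=\sum_\iota|f_\iota|A_*^{|\iota|}$, where the $f_\iota$ are the coefficients of $f$ and $A_*\ge4$ is so large that $\|\Ext f\|_{C^q(B_2)}\le C\|f\|_*$. This norm is submultiplicative. For every real polynomial $\ph$ the function $P_\ph:=\Ext(\ph^q)$ is a solution, and $\psi=P_t$.

\subsection{Solutions close to a model}
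The point of the first lemma is that $\theta_0$ is positive.

\begin{lemma}\label{l:conf}
Let $\sigma\ne0$. There is $\theta_0\in(0,\frac12)$ with this property. Let $u$ be a solution with $|u-\psi|\le\eps$ in $B_1$, where $\eps$ is small, and put $\varrho:=\eps^{(1+\theta_0)/\lambda}$. Then in $B_{1/2}$ the sets $\Lambda(u)$ and $Z$ coincide where $|t|\ge\varrho$, and $|u|\le C(\varrho+|x|)^\lambda$.
\end{lemma}

\begin{proof}
Let $X_0=(y_0,t_0,0)$ and suppose that $|u-\psi|\le c|t_0|^\lambda$ in $B_{|t_0|/8}(X_0)$, with $c$ small. We claim that $X_0\in\Lambda(u)$ if and only if $X_0\in Z$. This is clear if $X_0\notin Z$. If $X_0\in Z$, rescale so that $|t_0|=1$. Since $\psi\le-c'|z|^{2s}$ and $2s<2$, the solution $|X'-X_0'|^2-\frac n{1+a}z^2$ lies above $u$ on the boundary of $\{|X'-X_0'|<\frac1{16},\ |z|<z_0\}$, provided $z_0$ and then $c$ are small. By comparison $u(X_0)=0$.

It follows that $\Lambda(u)$ and $Z$ coincide in $B_{7/8}\cap\{|t|\ge C\eps^{1/\lambda}\}$. By (P1) and (P2),
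\[
|u-\psi|\le C\eps\,(|x|+\eps^{1/\lambda})^{\alpha_0}\quad\text{in }B_{3/4}.
\]
With $\theta_0:=\alpha_0/(2\lambda)$, the right side is at most $C\eps^{\theta_0}(\varrho+|x|)^\lambda$. This gives the bound on $u$, and the claim gives the rest.
\end{proof}

\begin{lemma}\label{l:HS}
There is $\kappa_0>0$ with this property. Let $P=\psi$ if $\sigma\ne0$, and $P=P_\ph$ with $\|\ph-t\|_*\le\kappa_0$ if $\sigma=0$. Let $u$ be a solution with $|u-P|\le\eps\le\kappa_0$ in $B_1$, and let $X_0=(y_0,t_0,0)\in\Gamma_\lambda(u)\cap B_{1/4}$. Put $b:=t_0$ in the first case and $b:=\ph(X_0')$ in the second. Then
\[
\langle u-P\rangle_{X_0,\rho}\le C\eps\rho^{\lambda-1}\qquad\text{for }\eps\le\rho\le\tfrac12 .
\]
If $b=0$, the exponent $\lambda-1$ can be replaced by $\lambda-\frac12$.
\end{lemma}

\begin{proof}
\noindent{\bf 1.} Assume $b=0$ and move the origin to $X_0$. Set $h:=u-P$, $\dot h:=X\cdot\nabla h-\lambda h$, $p':=p+2\lambda$ and
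\[
I:=\int_{B_{1/2}}|X|^{-p'-2}\,\dot h^2\dm,\qquad H:=\int_{B_{1/2}}|X|^{-p'-1}h^2\dm .
\]
By (P4), $H$ is finite. It suffices to show that $H\le C\eps^2$. Hardy's inequality for $|X|^{-\lambda}h$ along rays gives $H\le C(I+\eps^2)$.

Let $\sigma\ne0$. The Weiss energy $W(u,r):=r^{-p'}\big(\int_{B_r}|\nabla u|^2\dm-\frac\lambda r\int_{\de B_r}|z|^au^2\big)$ is nonnegative, because the frequency is at least $\lambda$. Its derivative is $2r^{-p'-2}\int_{\de B_r}|z|^a\dot h^2$ (see \cite{GP,GR}). Hence $I\le W(u,r)$ for $r\ge\frac12$. Integrating by parts,
\[
W(u,r)=W(h,r)-2r^{-p'}\int_{B_r}uL_a\psi,\qquad0\le-uL_a\psi\le hL_ah .
\]
Caccioppoli's inequality bounds both $\int|\nabla h|^2\dm$ and $\int hL_ah$ on $B_{1/2}$ by $C\eps^2$. Thus $I\le C\eps^2$.

Let $\sigma=0$, and put $Y:=X+(\ph-X'\cdot\nabla\ph)(\de_t\ph)^{-1}e_t$. Then $Y\cdot\nabla\ph=\ph$ and $|DY-\mathrm{Id}|\le C\kappa_0|X|$. On $\Lambda(u)$ we have $u=|\nabla_{X'}u|=0$, so $Y\cdot\nabla h-qh=0$ there. Let $\chi$ be a radial cutoff supported in $B_{5/8}\setminus\{0\}$. By (P1), the field
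\[
|z|^a\chi|X|^{-p'}\big((Y\cdot\nabla h-qh)\nabla h-\tfrac12|\nabla h|^2Y\big)
\]
has no flux through $\{z=0\}$. We integrate its divergence, and then integrate the term in $h\dot h$ by parts. The result is
\begin{align*}
p'\int\chi|X|^{-p'-2}\dot h^2\dm={}&\int(X\cdot\nabla\chi)|X|^{-p'-2}\Big((X\cdot\nabla h)\dot h-\tfrac12|X|^2|\nabla h|^2+\tfrac12p'qh^2\Big)\dm\\
&+O\Big(\kappa_0\int(\chi+|X||\nabla\chi|)\,|X|^{1-p'}|\nabla h|^2\dm\Big).
\end{align*}
Take $\chi=1$ on $B_{1/2}\setminus B_{2r}$ and $\chi=0$ on $B_r$, and let $r\downarrow0$. By (P6), $r^{-q}h(r\,\cdot)$ converges in $H^1_{\rm loc}$ to a $q$-homogeneous harmonic polynomial. For such a polynomial the large bracket has mean zero on spheres. Hence the inner cutoff contributes nothing in the limit. Caccioppoli's inequality on dyadic annuli now gives $I\le C\eps^2+C\kappa_0H$, and so $H\le C\eps^2$.

\step{2} In general $b$ is small, by Lemma \ref{l:conf} or because $b^q=P(X_0)\le\eps$. Let $P^b:=\psi(t-b,z)$, respectively $P^b:=P_{\ph-b}$. Step 1 gives
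\[
\langle u-P^b\rangle_{X_0,\rho}\le C(\eps+|b|)\rho^{\lambda-1/2}.
\]
If $b\ne0$, the quotient $(P-P^b)/b$ is uniformly close to $\de_t\psi$. Thus for a fixed $\rho$, and $\kappa_0$ small in terms of it, $c|b|\rho^{\lambda-1}\le\eps+C(\eps+|b|)\rho^{\lambda-1/2}$, with $c,C$ independent of $\rho$. A small $\rho$ yields $|b|\le C\eps$. We conclude because $|P-P^b|\le C|b|(\rho+|b|)^{\lambda-1}$ on $B_\rho(X_0)$; for $\sigma=0$ this holds since $\Ext$ preserves orders of vanishing.
\end{proof}

\subsection{Thick points}
Suppose that $\Gamma_\lambda(u)$ is thick at the origin, for some $\lambda$. We call $k$, or the radius $2^{-k}$, \emph{good} if \eqref{e:good} holds. We call $k_0$ a \emph{starting index} if, for every $m\ge1$, at least $c_0m$ of the integers in $[k_0,k_0+m)$ are good.

\begin{lemma}\label{l:start}
After decreasing $c_0$, there are arbitrarily large starting indices. Every blow-up along the corresponding radii has $n-1$ directions of invariance.
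\end{lemma}

\begin{proof}
For small $c_0$, the number of good integers below $k$, minus $c_0k$, tends to $+\infty$. A minimum point of this sequence on any half-line is a starting index. Starting indices are good, and $\cH^\gamma_\infty$ is upper semicontinuous under Hausdorff convergence of compact sets. By (P4), the subspace of invariance of the blow-up has dimension at least $\gamma>n-2$.
\end{proof}

Consequently, after a dilation, an isometry and a multiplication by a constant, we may assume that $0$ is a starting index and that $u$ is as close to $\psi$ in $B_2$ as we wish. The constants $\gamma,c_0$ are not affected.

\section{Holomorphic extension in the tangential variables}\label{s:ext}

\subsection{The complex domains}
Let $\beta>0$ be small. For $w=y+i\xi\in\C^d$ we set
\[
|w|_\beta:=\big(|y|^2+|\xi|^2+2|y\wedge\xi|\big)^{1/2}+\beta|\xi|,\qquad\Omega_r:=\{|w|_\beta<r\},\qquad\|f\|_r:=\sup_{\Omega_r}|f| .
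\]
The first summand is the Lie norm, which is a complex norm. Hence $\Omega_r$ is convex, its real points form the ball of radius $r$, $|w|\le|w|_\beta\le2|w|$, and
\begin{equation}\label{e:rot}
|e^\tau w|_\beta\le e^{\tau_1+\beta|\sin\tau_2|}\,|w|_\beta\qquad\text{for }\tau=\tau_1+i\tau_2 .
\end{equation}
For a unit vector $e\in\R^d$ let $\mathcal K_e:=\{X\in\R^{n+1}:X\perp e,\ |X|\le1\}+\overline B_\beta$. A direct computation gives
\begin{equation}\label{e:geo}
|y+ibe|_\beta=\max\{|X|:X\in(y,0)+b\,\mathcal K_e\}\qquad(b\ge0).
\end{equation}
If $w=y_0+ibe$ with $b>0$, the real zeros $y$ of $(w-y)^2$ satisfy $y-y_0\perp e$ and $|y-y_0|=b$. They are therefore interior points of $y_0+b\mathcal K_e$. By homogeneity and compactness,
\begin{equation}\label{e:cone}
|(w-y)^2|\ge c_\beta|w-y|^2\qquad\text{if }y\in\R^d\text{ and }|w|_\beta\le|y| .
\end{equation}

\subsection{The extension lemma}
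From now on, a constant $C$ in an exponent never depends on $\beta$.

\begin{lemma}\label{l:ext}
Let $\sigma\ne0$. There are $\kappa,c,C_\beta>0$, depending on $\beta$, with this property. Let $0<\eta<r\le1$. Let $A(w,x)$ be a continuous symmetric matrix field on $\Omega_r\times\R^2$, holomorphic in $w$, with $|A-\mathrm{Id}|\le\kappa$. Let $F:\Omega_r\to L^2(\R^2;\C^2)$ be bounded and holomorphic. Suppose that $W\in H^1(B_r)$ vanishes on $Z$ and that
\[
\int(A\nabla W\cdot\nabla\phi-F\cdot\nabla_x\phi)\dm=0\qquad\forall\,\phi\in H^1_0(B_r\setminus Z).
\]
Then $y\mapsto W(y,\cdot)$ extends to a holomorphic map $\Omega_{r-\eta}\to H^1(D_{c\eta})$, bounded by
\[
C_\beta\,\eta^{-C}\big(\|W\|_{L^2(B_r)}+\sup\nolimits_w\|F(w)\|_{L^2}\big).
\]
\end{lemma}

\begin{proof}
Normalize the last bracket to $1$. Caccioppoli's inequality bounds $W$ in $H^1(B_{r-\eta/4})$ by $C\eta^{-1}$. The mean value inequality in $w$ bounds the function $x\mapsto\sup_{\Omega_{r-\eta/8}}|F(\cdot,x)|$ in $L^2$ by $C\eta^{-C}$.

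\step{1} Fix $w_0=y_0+ib_0e\in\Omega_{r-\eta}$, with $b_0\ge0$, and put $X_0:=(y_0,0)$. Let $\|\cdot\|_e$ be the norm with unit ball $\mathcal K_e$, and set
\[
b(X):=\min\big\{b_0,\ (b_0+\eta/8-\|X-X_0\|_e)_+\big\}.
\]
Then $b=b_0$ on $B_{\beta\eta/8}(X_0)$ and $|\nabla_\perp b|+\beta|\nabla b|\le1$, where $\perp$ denotes the components orthogonal to $e$. Let $\chi$ be a standard cutoff for this ball, equal to $1$ on the ball of half the radius. Consider
\[
\Psi_{\zeta,h}(X):=X+\zeta\,b(X)\,e+\chi(X)\,h,\qquad\zeta\in\C,\ \dist(\zeta,[0,i])<2c\eta,\quad h\in\C^d,\ |h|<2c\eta .
\]
These maps do not change $x$, and they are the identity outside $B_{r-\eta/2}$. On the support of $b$ we have $X+b(X)\mathcal K_e\subset X_0+(b_0+\eta/8)\mathcal K_e$. The maximum in \eqref{e:geo} can only increase if $(y,0)$ is replaced by $(y,x)$, by symmetry and convexity. Hence the $y$-component of $\Psi_{\zeta,h}$ maps $B_{r-\eta/4}$ into $\Omega_{r-\eta/4}$. The formal pull-back of the equation under $\Psi_{\zeta,h}$ is therefore defined on $B_{r-\eta/4}$, and its coefficients and source are holomorphic in $(\zeta,h)$.

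\step{2} The pulled-back form is coercive. Indeed, let $A=\mathrm{Id}$, $h=0$ and $\zeta=i\zeta_2$ with $0\le\zeta_2\le1$. Put $J:=1+i\zeta_2\de_eb$. On the pair $(v,\bar v)$ the form equals
\[
J^{-1}\big(1-\zeta_2^2|\nabla_\perp b|^2\big)|v_e|^2+J|v_\perp|^2-2i\zeta_2\,\nabla_\perp b\cdot\operatorname{Re}(v_\perp\bar v_e).
\]
Its real part is $|J|^{-2}(1-\zeta_2^2|\nabla_\perp b|^2)|v_e|^2+|v_\perp|^2\ge c_\beta|v|^2$. The general case is a small perturbation of this one when $\kappa$ and $c$ are small.

By the Lax--Milgram lemma, the pulled-back equation has a unique solution $W_{\zeta,h}\in W+H^1_0(B_{r-\eta/4}\setminus Z)$. It is holomorphic in $(\zeta,h)$ and has norm at most $C_\beta\eta^{-C}$. For real parameters $\Psi_{\zeta,h}$ is bi-Lipschitz, and $W_{\zeta,h}=W\circ\Psi_{\zeta,h}$ by uniqueness.

\step{3} For $|h|<c\eta$, let $U(\zeta,h)\in H^1(D_{c\eta})$ be the mean of $W_{\zeta,h-y}(y_0+y,\cdot)$ over real $|y|<c\eta$. The map $U$ is holomorphic and bounded by $C_\beta\eta^{-C}$. For real parameters it equals $W(y_0+\zeta b_0e+h,\cdot)$. By the identity theorem $\de_\zeta U=b_0e\cdot\nabla_hU$, so $U$ is locally a function of $y_0+\zeta b_0e+h$. It therefore continues $y\mapsto W(y,\cdot)$ analytically along the segment $[y_0,w_0]$. These continuations along vertical segments define the required map.
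\end{proof}

\section{A uniqueness principle for sequences of holomorphic maps}\label{s:tower}

\subsection{Towers}
Given $\delta\in(0,\frac1{10})$, $\mu>0$ and $\eps_0\in(0,1)$, we put
\[
\eps_j:=\eps_0^{(1+\delta)^j},\qquad L_j:=\log(1/\eps_j),\qquad\eta_j:=\eps_j^\mu .
\]
Consider radii $\frac14\ge r_0>r_1>\dots$ and holomorphic maps $f_j:\Omega_{r_j}\to\C^{q-1}$, where $\C^{q-1}$ has the maximum norm. Let $R_j:=r_j+\eta_j$. Consider also a finite positive measure $\nu$ on $\R^d$ and holomorphic maps $K_y:\Omega_{|y|}\to\C^{q-1}$, depending measurably on $y\in\R^d$. We write
\begin{equation}\label{e:excess}
f_j^\rho:=f_j+\int_{\rho+\eta_{j+1}\le|y|<R_j}K_y\,d\nu(y),\qquad\cE_j(\rho):=\|f_j^\rho\|_\rho+\nu\{|y|<\rho+\eta_{j+1}\}.
\end{equation}

\begin{definition}
These data form a \emph{tower} if the following hold for some constant $C$.
\begin{itemize}
\item[(T1)] $\|f_j\|_{r_j}+\nu\{|y|<R_j\}\le C\eps_j$, and $e_j:=f_{j+1}-f_j^{r_{j+1}}$ satisfies $\|e_j\|_{r_{j+1}}\le\eps_{j+2}$.
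\item[(T2)] Either $r_{j+1}=r_j-3\eta_j$, or $r_{j+1}\le r_j-4\eta_j$ and $\cE_j(r_{j+1}+\eta_j)>\eps_{j+1}$.
\item[(T3)] $r_j\ge\eta_j^{1/2}$ and $\log(1/r_j)=o(L_j)$.
\item[(T4)] For $j\ge1$ and $R_{j+1}\le|y|<R_j$ one has $|K_y(w)|\le C(|y|-|w|_\beta)^{-n-q}$. The first component of $K_y$ is
\begin{equation}\label{e:kernel}
\big((w-y)^2+(g(w)-g(y))^2\big)^{-p/2},
\end{equation}
where $g=g_{j-1}$ is real and holomorphic on $\Omega_{r_{j-1}}$, with $|\nabla g|\le\kappa$.
\end{itemize}
Condition (T4) is dropped if $\nu=0$.
\end{definition}

\begin{proposition}\label{p:tower}
Let $\beta$ and $\mu$ be small in terms of $n,a,q,\delta$, and let $\kappa$ be small in terms of these and $\beta$. Then every tower satisfies $\inf_jr_j>0$.
\end{proposition}

\subsection{Two contour integrals}
Let $k$ be a large even integer and
\[
G(\zeta):=\zeta^{-k}\Big(\frac{\zeta+\zeta^{-1}}2\Big)^{2M}.
\]
We use two choices of $M$.
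\begin{itemize}
\item[(a)] $M=0$. We then put $\Xi:=Ce^{C\beta k}$.
\item[(b)] $M=\lceil\beta k/\Delta\rceil$, where $0<\Delta\le2$ and $k\Delta$ is large. We then put $\Xi:=Ce^{C\beta k\Delta}$, and we only consider radii whose ratios are at most $e^{3\Delta}$.
\end{itemize}
With a suitable absolute constant $C$,
\begin{equation}\label{e:G}
|G(e^\tau)|\le\Xi\,e^{-kb}\qquad\text{if }\tau_1=b-\beta'|\sin\tau_2|,\quad0\le\beta'\le5\beta,
\end{equation}
where $|b|\le4\Delta$ in case (b). This is obvious in case (a). In case (b) we have $|\cosh\tau|^2=\cosh^2\tau_1-\sin^2\tau_2\le\exp(C\Delta^2-\frac12\sin^2\tau_2)$, and $5\beta k|\sin\tau_2|-\frac M2\sin^2\tau_2\le C\beta^2k^2/M\le C\beta k\Delta$.

For $f$ holomorphic near $0\in\C^d$, let $\bar f(\zeta)$ be the mean of $f(\zeta\omega)$ over the real unit vectors $\omega$. Given a radius $R$, we integrate over small circles and define
\[
Sf(w):=\frac1{2\pi i}\oint f(\zeta w)\,G(\zeta)\frac{d\zeta}{1-\zeta},\qquad\cT f:=\frac1{2\pi i}\oint\bar f(R\zeta)\,G(\zeta)\frac{d\zeta}\zeta .
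\]
Thus $Sf$ is a weighted Taylor polynomial of $f$, and $\cT f$ is an average of Taylor coefficients. If $f$ is holomorphic on $\Omega_r$, then
\begin{gather}
\|Sf\|_\rho\le Ck\,\Xi\,(\rho/r)^k\|f\|_r\quad(\rho\ge r),\qquad\|f-Sf\|_\rho\le Ck\,\Xi\,(\rho/r)^k\|f\|_r\quad(\rho\le r),\label{e:S}\\
|\cT f|\le C\,\Xi\,(R/r)^k\|f\|_r .\label{e:T}
\end{gather}
To see this, move the contour to $\zeta=e^\tau$, $\tau_1=b-\beta|\sin\tau_2|$, and use \eqref{e:rot} and \eqref{e:G}. For the first bound take $b=\log(r/\rho)-1/k$. For the second take $b=\log(r/\rho)$ if this is at least $1/k$; the pole at $\zeta=1$ then produces the term $f$, since $G(1)=1$. If $\log(r/\rho)<1/k$, the second bound follows from the first. For \eqref{e:T} take $b=\log(r/R)$.

The next lemma says that $\cT$ is essentially positive on the kernels \eqref{e:kernel}. It is important that $\kappa$ does not depend on $k$.

\begin{lemma}\label{l:pos}
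Let $0<|y|<R'\le R$, let $g$ be real and holomorphic on $\Omega_{R'}$ with $|\nabla g|\le\kappa$, and let $K$ be the function \eqref{e:kernel}. If $\kappa$ is small in terms of $n,a,\beta$, then
\[
\cT K\ge|y|^{-p}\Big(c\,k^{-1}(R/|y|)^k-C_\beta\,k^2\,\Xi\,(R/R')^k\Big).
\]
\end{lemma}

\begin{proof}
Let $K^0$ be the kernel for $g=0$, and put $l:=\log(R/|y|)$, $l':=\log(R'/|y|)$.

\step{1} We claim that $\tau\mapsto(\bar K-\bar K^0)(|y|e^\tau)$ extends holomorphically to
\[
\mathcal O:=\big\{-1<\tau_1<\min\{\beta|\sin\tau_2|,\ l'-5\beta|\sin\tau_2|\}\big\},
\]
where it is bounded by $C_\beta\kappa^2|y|^{-p}\dist(\tau,i\pi\mathbb Z)^{2s-2}$. We have $|g(w)-g(y)|\le\kappa|w-y|$ on $\Omega_{R'}$. If $d=1$ this proves the claim, since then $p=2-2s$ and $|(w-y)^2|=|w-y|^2$.

Let $d\ge2$. Write $w=|y|e^\tau\omega$ with $\omega=\cos\vartheta\,y/|y|+\sin\vartheta\,\omega'$, so that the mean is taken with density $\sin^{d-2}\vartheta$ on $[0,\pi]$. We replace this interval by the path
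\[
\vartheta=v-ih(v)\operatorname{sign}(\sin\tau_2),\qquad h(v):=2\beta\min\{\sin v,|\sin\tau_2|\},\qquad0\le v\le\pi .
\]
On it $|\omega|_\beta\le e^{2h}$, so $w\in\Omega_{R'}$ for $\tau\in\mathcal O$. With $u_\pm:=e^{\tau\pm i\vartheta}-1$ we have
\[
(w-y)^2=|y|^2u_+u_-,\qquad|w-y|^2=\tfrac12|y|^2(|u_+|^2+|u_-|^2).
\]
By symmetry let $0\le\tau_2\le\pi/2$. Then $|u_\pm|$ is comparable to $|\tau_1\pm h|+|\tau_2\pm v|$. Both quantities are comparable to $|\tau|+v$, with constants depending on $\beta$. This is clear for $u_+$, and for $u_-$ when $|v-\tau_2|\ge\tau_2/4$. In the remaining case $h\ge\frac32\beta\sin\tau_2$, so that $h-\tau_1\ge\max\{\frac12\beta\sin\tau_2,-\tau_1\}$.

Hence the kernels have no singularity on the path, and there
\[
|K-K^0|\le C_\beta\kappa^2|K^0|\le C_\beta\kappa^2|y|^{-p}(|\tau|+v)^{-p}.
\]
Their branches are determined by continuity, as $\mathcal O\times[0,\pi]$ is simply connected. By Cauchy's theorem the path can be kept fixed under small changes of $\tau$, so the integral is holomorphic in $\tau$. For $\tau_1$ near $-1$ the path can be moved back to $[0,\pi]$. Integration against $v^{d-2}dv$ proves the claim, because $d-1-p=2s-2<0$.

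\step{2} Pizzetti's formula gives $\bar K^0(\zeta)=|y|^{-p}\sum_{i\ge0}c_{2i}(\zeta/|y|)^{2i}$, with
\[
c_{2i}=\frac{(p/2)_i\,(3/2-s)_i}{i!\,(d/2)_i}\ge c\,(1+i)^{1-2s}.
\]
Write $G(\zeta)=\sum\pi_i\zeta^{-i}$. Here $\pi_i\ge0$ and only even $i$ occur. The probability distribution $\pi_ie^{il}/G(e^{-l})$ is binomial, with mean $k+2M\tanh l\in[k,2k]$ and variance at most $2M\ll k^2$. At least half of its mass lies in $[k/2,3k]$. Therefore
\[
\cT K^0=|y|^{-p}\sum_{i\ge0}\pi_ic_ie^{il}\ge c\,k^{1-2s}|y|^{-p}G(e^{-l}).
\]

\step{3} We compute $\cT(K-K^0)$ on the contour $\zeta=e^{\tau-l}$, where $\tau$ runs along the right boundary of $\mathcal O$ shifted by $-1/k$. On it $\dist(\tau,i\pi\mathbb Z)\ge c(1/k+|\sin\tau_2|)$. By \eqref{e:G}, the part where $\tau_1=l'-5\beta|\sin\tau_2|-1/k$ contributes at most $C_\beta k^2\Xi\,|y|^{-p}(R/R')^k$.

On the other part $\tau_1=\beta|\sin\tau_2|-1/k\le l$. The derivative of $b\mapsto\log G(e^b)$ lies in $[-2k,-k]$ for $-l-1/k\le b\le0$. Hence
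\[
|G(e^{\tau-l})|\le G(e^{\tau_1-l})\le e^2\,G(e^{-l})\,e^{-\beta k|\sin\tau_2|},
\]
and this part contributes at most $C_\beta\kappa^2k^{1-2s}|y|^{-p}G(e^{-l})$. For small $\kappa$ it is absorbed by the bound of Step 2. Finally $G(e^{-l})\ge e^{kl}$.
\end{proof}

\subsection{Proof of Proposition \ref{p:tower}}
The index $j$ is always large, so that constant factors are absorbed by small powers of $\eps_j$.

\step{1} Let $j\le i<J$ and $k\le\eta_j^{-1/4}$, and put
\[
\cB:=\eps_j^{1-C\mu}r_j^{-k}+\eps_J^{1-C\mu}r_J^{-k}+\sum_{j<l<J}\eps_l^{1+\delta/2}r_l^{-k}.
\]
We claim that, in either of the cases (a) and (b),
\begin{equation}\label{e:key}
\eps_{i+1}^{1+C\mu}\,r_{i+1}^{-k}\le\Xi^2\cB\qquad\text{whenever }r_{i+1}\ne r_i-3\eta_i .
\end{equation}
Near the origin we have the identity
\begin{equation}\label{e:sum}
f_j+\int_{R_J\le|y|<R_j}K_y\,d\nu+\sum_{l=j}^{J-1}e_l-f_J=0 .
\end{equation}
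We apply $\cT$ to its first component, with $R=R_j$ and with $k+2(n+q)$ in place of $k$. For $R_{l+1}\le|y|<R_l$ we use Lemma \ref{l:pos}, with $R'=R_j$ if $l=j$ and $R'=r_{l-1}$ if $l>j$. This annulus has mass at most $C\eps_l=C\eps_{l-1}^{1+\delta}$. For the other terms we use \eqref{e:T} and (T1). By (T3), fixed powers of $1/r_l$ cost at most $\eps_l^{-C\mu}$. Since $\nu\ge0$, we obtain
\begin{equation}\label{e:moment}
\int_{R_J\le|y|<R_j}|y|^{-k-n-q}\,d\nu\le Ck^3\,\Xi\,\cB .
\end{equation}

Let $\rho:=r_{i+1}+\eta_i$. By (T3), the $k$-th powers of $r_{i+1}$, $\rho$ and $\rho+\eta_{i+1}$ are comparable. We assign a radius to each term of \eqref{e:sum}: $r_j$ to $f_j$, $r_{l+1}$ to $e_l$, $r_J$ to $f_J$, and $|y|\rho/(\rho+\eta_{i+1})$ to $K_y$. On its domain, $K_y$ is then bounded by $C(\eta_{i+1}|y|)^{-n-q}$. The terms of radius at least $\rho$ add up to $f_i^\rho$. By \eqref{e:sum}, $f_i^\rho$ equals $\mathrm{Id}-S$ applied to these terms, minus $S$ applied to the others. Thus \eqref{e:S} and \eqref{e:moment} give
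\[
\|f_i^\rho\|_\rho\le Ck^4\,\Xi^2\,\eta_{i+1}^{-n-q}\rho^k\cB .
\]
By \eqref{e:moment} and (T1), the same bound holds for $\nu\{|y|<\rho+\eta_{i+1}\}$. Now (T2) yields \eqref{e:key}.

\step{2} We show that $\Delta_j:=\log(r_j/r_{j+1})\le2$. Use case (a) with $L_j\le k\le L_j+2$, so that $\Xi^2\le\eps_j^{-C\beta}$. By (T3), the sequence $\eps_l^{1+\delta/4}r_l^{-k}$, $l\ge j$, tends to zero. Let $\mathcal M$ be its maximum. We claim that $\mathcal M\le r_j^{-k}$.

This is clear if the maximum is attained at $j$. If it is attained at $i+1>j$, then $r_{i+1}\ne r_i-3\eta_i$, for otherwise the term of index $i$ would be larger. Letting $J\to\infty$ in \eqref{e:key}, we get
\[
\mathcal M\le\eps_j^{\delta/4-C\mu-C\beta}\,(r_j^{-k}+\mathcal M),
\]
which proves the claim. The term of index $j+1$ now gives $k\Delta_j\le(1+\delta)(1+\delta/4)L_j\le2k$.

\step{3} Suppose that $\sum\Delta_j=\infty$. Then $\Delta_j\ge j^{-2}$ for infinitely many $j$. Since the $\Delta_j$ are bounded, there are arbitrarily large $j$ with
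\[
\Delta_j\ge j^{-2}\qquad\text{and}\qquad\Delta_{j+1}\le(1+\delta/2)\Delta_j .
\]
Use case (b), with $\Delta=\Delta_j$ and $|k\Delta-(1+\delta/4)\delta L_j|\le2$. Again $\Xi^2\le\eps_j^{-C\beta}$. The choice of $k$ gives
\[
\eps_jr_j^{-k}+\eps_{j+2}r_{j+2}^{-k}\le C\eps_j^{\delta^2/8}\,\eps_{j+1}r_{j+1}^{-k}.
\]
Since $\Delta_j\gg\eta_j/r_j$, we may apply \eqref{e:key} with $i=j$ and $J=j+2$. We find $1\le\eps_j^{\delta^2/8-C\mu-C\beta}$, which is false for small $\beta$ and $\mu$. \qed

\medskip
In the next two sections the parameters are chosen in this order: first $\delta$, then $\beta$ and $\mu$, then $\kappa$, and finally $\eps_0$, which may also depend on $\gamma$ and $c_0$.

\section{Points with frequency $2m-1+s$ and $2m+2s$}\label{s:slit}

\subsection{Charts}
Let $\sigma\ne0$. We put $\alpha:=\frac1{10}$, $\theta:=\alpha\theta_0/2$, $Q_r:=\{|y|<r,\ |x|<r\}$ and
\[
[h]_\ell:=\ell^{-a/2}\|\nabla_xh\|_{L^2(D_\ell)} .
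\]
By Poincar\'e's inequality, $[h]_\ell$ controls the quadratic mean of $h$ on $D_\ell$ when $h$ vanishes on $Z$. Choose positive integers $m_0,\dots,m_{q-2}$ such that $m_*:=m_i(q-i+\alpha)$ does not depend on $i$, and set $\ell_j:=\eps_j^{1/m_*}$. We take $\delta$ and $\mu$ so small that
\begin{equation}\label{e:small}
(\ell_j/\ell_{j+1})^{\lambda+1},\quad\eps_j/\eps_{j+2},\quad\eta_j^{-C}\ \le\ \ell_j^{-\theta/(4\lambda)}
\end{equation}
for each of the finitely many exponents $C$ met below. Let $C_*:=1+\sum_{i\le q-2}[\psi_i]_4$.

\begin{definition}
Let $\ell=\ell_j$. A \emph{chart} at stage $j$, of radius $r\in[\eta_j^{1/2},\frac14]$, consists of functions $g,c,T,v$ as follows.
\begin{itemize}
\item[(C1)] $g(w)$, $c(w)$ and $T(w,x)$ are real and holomorphic in $w\in\Omega_r$, and $T$ is smooth on $\Omega_r\times\R^2$ and even in $z$. They satisfy
\[
\|g\|_{C^2}+\|c-1\|_{C^0}+\|T-t\|_{C^1}\le\sum_{i<j}\ell_i^{\alpha/2}.
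\]
For $|x|\le4\ell$ one has $T=g+Nt$, where $N:=(1+(\nabla g)^2)^{1/2}$. We put $\Phi(y,x):=(y,T(y,x),z)$.
\item[(C2)] $v\in H^1(\Phi(Q_r))$ vanishes on $\Phi(Z)$ and is harmonic elsewhere. On $\Phi(Q_r)$,
\[
\|u-v\|_{L^\infty}+\ell^{-a/2}\|u-v\|_{L^2}\le\ell^{\lambda+\alpha+\theta}.
\]
\item[(C3)] $V:=v\circ\Phi$ extends to a holomorphic map $\Omega_r\to H^1(D_{4\ell})$, and $[V(w)-c(w)\psi]_{4\ell}\le C_*\ell^{\lambda+\alpha}$.
\item[(C4)] $\Phi^{-1}(\Lambda(u))$ and $Z$ coincide in $Q_r\cap\{|t|\ge\ell/10\}$.
\end{itemize}
\end{definition}

Let $\sum_ia_i(w)\psi_i$ be the projection of $V(w)$ onto the closed span of the $\psi_i$, for the Dirichlet form on $D_{4\ell}$. The $a_i$ are real and holomorphic, and (C3) gives
\begin{equation}\label{e:ai}
|a_i|\le C\ell^{q-i+\alpha}\quad(i<q),\qquad|a_q-c|\le C\ell^\alpha .
\end{equation}
The coefficient $a_{q-1}$ can be removed by moving the graph of $g$. The lower ones measure the splitting of the free boundary, and we collect them in
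\[
f:=(a_0^{m_0},\dots,a_{q-2}^{m_{q-2}}),\qquad\|f\|_r\le C\eps_j .
\]

\subsection{The inductive step}
\begin{proposition}\label{p:step}
Let $\eps_0$ be small, and consider a chart at stage $j$ of radius $r$.
\begin{itemize}
\item[(i)] If $(y_1,t_1,0)\in\Gamma_\lambda(u)\cap\Phi(Q_{r-\eta_j})$, then $|t_1-g(y_1)|\le\ell_{j+1}/2$ and $|f(y_1)|\le\eps_{j+2}$.
\item[(ii)] If $\eta_{j+1}^{1/2}\le r'\le r-3\eta_j$ and $\|f\|_{r'}\le\eps_{j+1}$, there is a chart at stage $j+1$ of radius $r'$, whose functions $f'$ and $g'$ satisfy $\|f'-f\|_{r'}\le\eps_{j+2}$ and $\|g'-g\|_{r'}\le C\ell_j^{1+\alpha}$.
\end{itemize}
\end{proposition}

\begin{proof}
We write $\ell=\ell_j$, $\ell'=\ell_{j+1}$ and $\eta=\eta_j$. Derivatives in $w$ are estimated by Cauchy's inequalities, at the cost of a factor $\eta^{-C}$.

\step{1} \emph{Expansion on the slices.} Off $Z$ we have $\Div(|z|^aA\nabla V)=0$, where $A=T_t\,D\Phi^{-1}D\Phi^{-\top}$. The $x$-block of $A$ is
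\begin{equation}\label{e:A}
A_{xx}=\begin{pmatrix}(1+(\nabla_yT)^2+T_z^2)/T_t&-T_z\\-T_z&T_t\end{pmatrix}.
\end{equation}
On $D_{4\ell}$ this equals $N\,\mathrm{Id}+O(\ell)$. The equation, tested in $x$ against $\phi\in H^1_0(D_{4\ell}\setminus Z)$, persists for complex $w$. Each term containing a $y$-derivative gains a factor $\ell$ by Poincar\'e's inequality. Testing with the conjugate of $V-\sum a_i\psi_i$, we find
\begin{equation}\label{e:slice}
\Big[V(w)-\sum_ia_i(w)\psi_i\Big]_{4\ell}\le\eta^{-C}\ell^{\lambda+1}\le\ell^{\lambda+1/2}\qquad\text{for }w\in\Omega_{r-\eta}.
\end{equation}

\step{2} \emph{The contact set.} Let $|y_1|<r-\eta$ and $X_0:=\Phi(y_1,0)$. Put
\[
\hat t:=\frac{t-g(y_1)-\nabla g(y_1)\cdot(y-y_1)}{N(y_1)},\qquad P:=c(y_1)\,\psi(\hat t,z).
\]
As $\hat t$ is a Euclidean coordinate, $P$ is a solution. On $B_{2\ell}(X_0)$ the function $\hat t$ differs by $O(\ell^2)$ from the $t$-component of $\Phi^{-1}$, and the two agree for $y=y_1$. By (C2), (C3) and (P1),
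\begin{equation}\label{e:close}
|u-P|\le C\ell^{\lambda+\alpha}\qquad\text{in }B_\ell(X_0).
\end{equation}
We apply Lemma \ref{l:conf} in these balls, and we use (C4). With $\varrho:=C\ell^{1+(\alpha+2\theta)/\lambda}$ we obtain, in $Q_{r-\eta}$,
\begin{equation}\label{e:conf}
\Phi^{-1}(\Lambda(u))=Z\ \text{ where }|t|\ge\varrho,\qquad|u\circ\Phi|\le C(\varrho+|x|)^\lambda\ \text{ where }|x|\le\ell/4 .
\end{equation}
Note that $\ell^{1+\alpha}\ll\varrho\ll\ell'$.

\step{3} \emph{Proof of (i).} By \eqref{e:conf}, the point $X_1=(y_1,t_1,0)$ lies within $2\varrho$ of $X_0$. Let $\rho:=\ell^{\theta/\lambda}$. Lemma \ref{l:HS} and \eqref{e:close} give $\langle u-P\rangle_{X_1,\rho\ell}\le C\ell^{\lambda+\alpha}\rho^{\lambda-1}$. On the cylinder $(y_1,0)+Q_{\rho\ell/4}$ we have
\[
(u-P)\circ\Phi=\sum_ia_i(y_1)\psi_i-c(y_1)\psi+O(\ell^{\lambda+\alpha+\theta})
\]
in quadratic mean, by (C2), \eqref{e:slice} and the bound on $\nabla_yV$. Since $\ell^\theta=\rho^\lambda$, orthogonality gives $|a_i(y_1)|(\rho\ell)^{i+\sigma}\le C\ell^{\lambda+\alpha}\rho^{\lambda-1}$ for $i\le q-2$. Hence $|a_i(y_1)|\le C\rho\,\ell^{q-i+\alpha}$, and $|f(y_1)|\le C\rho\,\eps_j\le\eps_{j+2}$.

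\step{4} \emph{The new coordinates.} Let $\chi(x)$ be a standard radial cutoff, equal to $1$ on $D_\ell$ and supported in $D_{2\ell}$. Define
\[
b_0:=-a_{q-1}/c,\qquad b:=\chi b_0,\qquad g':=g+Nb_0,\qquad c':=a_q,\qquad T':=T+Nb+\chi\,(N'-N)\,t,
\]
where $N'$ corresponds to $g'$. By \eqref{e:ai}, $|b_0|+|T'-T|\le C\ell^{1+\alpha}$ and $|\nabla_xb|\le C\ell^\alpha$ on $\Omega_{r-\eta}$. Hence (C1) holds at stage $j+1$. Moreover \eqref{e:conf} holds for $\Phi'$, with $2\varrho$ and $\ell/8$ in place of $\varrho$ and $\ell/4$. This gives (C4).

\step{5} \emph{The new harmonic function.} In this step $x$ refers to the coordinates $\Phi'$. Multiply $u$ by a cutoff to get a function $\tilde u$ which vanishes for $|x|\le2\varrho$ and equals $u$ for $|x|\ge3\varrho$. It vanishes on $\Phi'(Z)$. Let $v'$ be harmonic in $\Phi'(Q_{r-2\eta}\setminus Z)$, with $h:=\tilde u-v'$ in $H^1_0$ of this set. Put $H:=\sup|h|<\infty$.

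The function $h$ is harmonic in that set where $|x|>3\varrho$. By the maximum principle, $H$ is its supremum over $\{|x|\le4\varrho\}$. Let $K$ be a large constant. On a ball of radius $K\varrho$ centred on $\{x=0\}$ we have $|\tilde u|\le C(K\varrho)^\lambda$. Hence $(|v'|-C(K\varrho)^\lambda)_+$, extended by zero, is subharmonic in this ball and at most $H$. If $K$ is large, (P2) gives $|v'|\le C(K\varrho)^\lambda+H/2$ for $|x|\le4\varrho$. Therefore $H\le C\varrho^\lambda$.

Testing the equation of $h$ with $(1-\chi)^2h$ gives $\int|\nabla((1-\chi)h)|^2\dm\le CH^2\ell^a$. By Poincar\'e's inequality,
\begin{equation}\label{e:defect}
\|u-v'\|_{L^\infty}+\ell^{-a/2}\|u-v'\|_{L^2}\le C\varrho^\lambda\le C\ell^{\lambda+\alpha+2\theta}.
\end{equation}
In view of \eqref{e:small}, this gives (C2) at stage $j+1$.

\step{6} \emph{Comparison in the complex domain.} Let $V':=v'\circ\Phi'$ and $W:=V'-V-cb\,\de_t\psi$. The maps $\Phi$ and $\Phi'$ agree for $|x|\ge2\ell$, and $u$ is $O(\ell^\lambda)$ in quadratic mean on the remaining tube. Thus (C2) and \eqref{e:defect} give
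\[
\|W\|_{L^2(B_{r-2\eta})}\le C\ell^{\lambda+\alpha+\theta+a/2}.
\]
Off $Z$ we have $\Div(|z|^a(A'\nabla W+\cR))=0$, where
\[
\cR:=(A'-A)\nabla V+A'\nabla(cb\,\de_t\psi).
\]
This field is holomorphic in $w$ and supported in $D_{2\ell}$. We measure it in the norm $\ell^{-a/2}\|\cdot\|_{L^2(D_{2\ell})}$, for $w\in\Omega_{r-2\eta}$. Its $y$-component satisfies $\Div_y\cR_y=O(\eta^{-C}\ell^\lambda)$. By \eqref{e:A},
\[
A'_{xx}-A_{xx}=N\begin{pmatrix}-b_t&-b_z\\-b_z&b_t\end{pmatrix}+O(\ell^{2\alpha}).
\]
Using (C3) and the equation of $\psi$, we deduce that off $Z$
\[
\cR_x=cN\,|z|^{-a}(-\de_z,\de_t)\big(b\,|z|^a\de_z\psi\big)+O(\ell^{\lambda+2\alpha}).
\]
After multiplication by $|z|^a$, the first term is divergence free off $Z$. Consider the functional
\[
\phi\mapsto\int_{D_{2\ell}}(\cR_x\cdot\nabla_x\phi-\phi\,\Div_y\cR_y)\,|z|^adx
\]
on the functions of $H^1(D_{2\ell})$ which vanish on $Z$. By the above and Poincar\'e's inequality, it is bounded by $C\ell^{\lambda+2\alpha+a/2}\|\nabla_x\phi\|_{L^2}$. The Riesz theorem writes it as $-\int F\cdot\nabla_x\phi\,|z|^adx$, with $F$ holomorphic in $w$ and $\|F\|_{L^2}\le C\ell^{\lambda+2\alpha+a/2}$. Lemma \ref{l:ext} now shows that $W$, and hence $V'$, extends to $\Omega_{r-3\eta}$, with
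\[
[W(w)]_\ell\le\eta^{-C}\ell^{\lambda+\alpha+\theta}.
\]

\step{7} \emph{Proof of (ii).} On $D_\ell$ we have $cb\,\de_t\psi=-a_{q-1}\psi_{q-1}$. By \eqref{e:slice},
\[
\Big[V'-\sum_{i\ne q-1}a_i\psi_i\Big]_{4\ell'}\le\eta^{-C}(\ell/\ell')^{1/2}\,\ell^{\lambda+\alpha+\theta}.
\]
By \eqref{e:small}, the right side is much smaller than $(\ell')^{\lambda+\alpha}$, and $|a_i'-a_i|\le\ell^{q-i+\alpha+\theta/2}$ for $i\le q-2$. This gives $\|f'-f\|_{r'}\le\eps_{j+2}$. By orthogonality and (C3),
\[
\Big[\sum_{i>q}a_i\psi_i\Big]_{4\ell'}\le C_*(\ell'/\ell)^{\lambda+1}\ell^{\lambda+\alpha}\ll(\ell')^{\lambda+\alpha}.
\]
Finally, $\|f\|_{r'}\le\eps_{j+1}$ means that $|a_i|\le(\ell')^{q-i+\alpha}$ on $\Omega_{r'}$ for $i\le q-2$. By the choice of $C_*$, (C3) holds at stage $j+1$.
\end{proof}

\subsection{Analyticity at thick points}
\begin{proposition}\label{p:slit}
Let $\sigma\ne0$ and let $\Gamma_\lambda(u)$ be thick at $0$. Then $\sigma=s$, and $0$ is an analytic point.
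\end{proposition}

\begin{proof}
By Lemma \ref{l:start} we may assume that $0$ is a starting index and that $|u-\psi|\le\ell_0^{\lambda+1}$ in $B_1$. By Lemma \ref{l:conf}, the functions $g=0$, $c=1$, $T=t$, $v=\psi$ form a chart at stage $0$ of radius $r_0=\frac14$.

Given the chart at stage $j$, with functions $f_j$ and $g_j$, let $r_{j+1}$ be the largest number $r_j-i\eta_j$, with $i\ge3$ an integer, such that $\|f_j\|_{r_{j+1}}\le\eps_{j+1}$. We show in Step 2 that it exists and is at least $\eta_{j+1}^{1/2}$. Proposition \ref{p:step} then provides the next chart. It also gives $|g_j(0)|\le\ell_j$ by induction.

\step{1} Let $\omega\in(0,1)$, and let $\eps_j$ be small in terms of $\omega$ and the fixed parameters. We claim that, for every good radius $\rho\in[\eta_j,r_j/2]$,
\[
\|f_j\|_\rho>\eps_{j+1}\quad\Longrightarrow\quad\|f_j\|_{\rho/2}\le\omega\|f_j\|_\rho .
\]
Otherwise, along a sequence of counterexamples with $\eps_j\to0$, the maps $f_j(\rho\,\cdot)/\|f_j\|_\rho$ converge to a nonzero holomorphic map on $\Omega_1$. The sets $\rho^{-1}\Gamma_\lambda(u)\cap B_{1/4}$ converge to a compact set $E$ with $\cH^\gamma_\infty(E)\ge c_0$. By Proposition \ref{p:step}(i), $E$ lies in a Lipschitz graph over $\R^d$, and the limit map vanishes on its projection. This projection has dimension greater than $d-1$, which is impossible for the real zeros of a nonzero analytic function.

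\step{2} Let $\rho_j$ be the largest radius in $[\eta_j,r_j]$ with $\|f_j\|_{\rho_j}\le\eps_{j+1}$, and $\rho_j:=\eta_j$ if there is none. By Step 1, the interval $(\rho_j/2,r_j]$ contains at most $o_jL_j$ good radii, where $o_j\to0$ as $\eps_j\to0$, uniformly in $u$. Inductively $r_{i+1}\ge\rho_i/2$ for $i<j$. Since $0$ is a starting index,
\[
\log(1/\rho_j)\le\frac C{c_0}\Big(1+\sum_{i\le j}o_iL_i\Big).
\]
The $L_i$ grow geometrically. Hence the right side is $o(L_j)$, and it is at most $\mu L_j/2$ for all $j$ if $\eps_0$ is small. So $\rho_j\ge\eta_j^{1/2}$, the radius $r_{j+1}$ exists, and $r_{j+1}\ge\rho_j-3\eta_j\ge\rho_j/2\ge\eta_{j+1}^{1/2}$.

\step{3} We have built a tower with $\nu=0$. By Proposition \ref{p:tower}, $r_\infty:=\inf r_j>0$. The $g_j$ converge on $\Omega_{r_\infty}$ to a real holomorphic function $g$, and $|g-g_j|\le C\ell_j^{1+\alpha}$. We let $j\to\infty$ in (C4). If $\sigma=2s$, then $\Lambda(u)$ contains a thin neighbourhood of $0$, which contradicts $0\in\Gamma(u)$. If $\sigma=s$, then $\Lambda(u)=\{z=0,\ t\le g(y)\}$ near $0$. By \eqref{e:close}, at each point of the graph of $g$ the blow-up along the radii $\ell_j$ is $\lambda$-homogeneous. Thus (II) holds.
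\end{proof}

\section{Points with frequency $2m$}\label{s:even}

\subsection{Approximation to infinite order}
In this section $\sigma=0$, so that $\lambda=q$ is even.

\begin{lemma}\label{l:drop}
Given $\gamma>n-2$ and $c_0,\omega>0$, there are $\kappa_1,C_1>0$ with this property. Let $u$ be a solution in $B_1$ with $0\in\Gamma_q(u)$ and $\cH^\gamma_\infty(\Gamma_q(u)\cap B_{1/4})\ge c_0$. Let $\ph(0)=0$, $\|\ph-t\|_*\le\kappa_1$ and $|u-P_\ph|\le\eps\le\kappa_1$ in $B_1$. Then there is a polynomial $\ph'$ with
\[
\ph'(0)=0,\qquad\|\ph'-\ph\|_*\le C_1\eps,\qquad|u-P_{\ph'}|\le\omega\eps\ \text{ in }B_{1/2}.
\]
\end{lemma}

\begin{proof}
Consider a sequence $(u_k,\ph_k,\eps_k)$ satisfying the hypotheses with $\kappa_1\to0$. It suffices to obtain the conclusion along a subsequence, with $C_1$ depending only on $n,a,q,\omega$.

\step{1} By (P1), $h_k:=(u_k-P_{\ph_k})/\eps_k$ converges weakly in $H^1_{\rm loc}$ to some $h$ with $|h|\le1$. The measure $\nu_\infty:=-L_ah$ is nonnegative and supported in $\{x=0\}$. The sets $\Gamma_q(u_k)\cap B_{1/4}$ converge to a compact set $E\subset\{x=0\}$ of dimension greater than $d-1$. By Lemma \ref{l:HS},
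\begin{equation}\label{e:vanish}
\langle h\rangle_{X_0,\rho}\le C\rho^{q-1}\quad(X_0\in E),\qquad\langle h\rangle_{0,\rho}\le C\rho^{q-1/2}.
\end{equation}

\step{2} We claim that $\nu_\infty=0$. If $a\ge0$ this holds because $\{x=0\}$ has zero capacity. Let $a<0$, and let $\phi^\circ(y,\rho)$ denote the mean of a function $\phi(y,\cdot)$ on the circle $\{|x|=|\rho|\}$. This operation is the orthogonal projection, for the Dirichlet form, onto the functions of $(y,|x|)$. On these the form has weight $|\rho|^{1+a}$ in $\R^{d+1}$. Since $1+a<1$, there is a weakly continuous trace on $\{\rho=0\}$.

The sets $\{\ph_k=0\}$ are graphs $t=g_k(y)$ with $g_k\to0$ in $C^1$. The continuous functions $h_k(y,t+g_k(y),z)$ are nonnegative on $\{x=0\}$ and converge weakly to $h$. Hence $h^\circ\ge0$ on $\{\rho=0\}$.

For compactly supported $\phi$, the integral $\int\nabla h\cdot\nabla\phi\dm$ does not change if $\phi$ is replaced by $\phi^\circ$, and it is nonnegative if the trace of $\phi^\circ$ is. Indeed, for Lipschitz $\phi$ it equals $\int\phi\,d\nu_\infty$, and the general case follows by density. On the other hand, let $\zeta=\zeta^\circ\ge0$ be a cutoff. From $h_kL_ah_k\ge0$ and lower semicontinuity,
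\[
\int\nabla h^\circ\cdot\nabla(\zeta h^\circ)\dm=\int\nabla h\cdot\nabla(\zeta h)\dm\le0 .
\]
Thus $\int\nabla h^\circ\cdot\nabla(\zeta(\phi-h^\circ))\dm\ge0$ for every $\phi=\phi^\circ$ with nonnegative trace. This is the variational inequality of problem \eqref{e:pb} in $\R^{d+1}$, with exponent $1+a$.

Every point of $E$ is a nodal point of $h^\circ$. Indeed, by \eqref{e:vanish} it is a zero, and hence a minimum, of the trace. A nonzero weighted normal derivative would force growth of order $-a<1$, against \eqref{e:vanish}. Since $\dim_{\cH}E>d-1$, (P5) gives $h^\circ=0$, and so $\nu_\infty=0$.

\step{3} Now $h$ is harmonic. For $i\le q-2$ the analytic functions $\de_t^ih(y,0,0)$ vanish on $E$, hence identically. Truncate the expansion of $h$ in (P3) at a degree depending only on $\omega$, so that the remainder is much smaller than $\omega$ in $L^2(B_{3/4})$. The truncated sum has the form $\Ext(q\,t^{q-1}\chi)$, with $\|\chi\|_*\le C_1$. By \eqref{e:vanish}, $\chi(0)=0$. Put $\ph_k':=\ph_k+\eps_k\chi$. Then $(u_k-P_{\ph_k'})/\eps_k$ converges in $L^2(B_{3/4})$ to the remainder, and we conclude by (P1).
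\end{proof}

Let $\Gamma_q(u)$ be thick at $0$. By (P6) and Lemma \ref{l:start} we may assume that $r^{-q}u(r\,\cdot)\to\psi$. For a fixed small $\kappa$ we set
\[
e(r):=\inf\Big\{\sup_{B_r}|u-r^qP_\ph(\cdot/r)|:\ \|\ph-t\|_*\le\kappa\Big\}.
\]

\begin{corollary}\label{c:flat}
For every $K$ one has $e(r)=O(r^K)$ as $r\downarrow0$.
\end{corollary}

\begin{proof}
Choose $\omega$ with $2^q\omega^{c_0}\le2^{-K}$. Begin at a large starting index, with $\ph=t$, and halve the radius repeatedly. The substitution $\ph\mapsto2\ph(\cdot/2)$ does not increase $\|\ph-t\|_*$, because $\ph(0)=0$. It multiplies the bound on the rescaled error by $2^q$. At good radii Lemma \ref{l:drop} gains a factor $\omega$. After $m$ steps the error has been multiplied by at most $2^{-Km}$. The changes of $\ph$ therefore have a small sum, and the lemma remains applicable.
\end{proof}

\subsection{Analyticity at thick points}
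\begin{proposition}\label{p:even}
If $\Gamma_q(u)$ is thick at $0$, then $0$ is an analytic point.
\end{proposition}

\begin{proof}
Fix $\delta$ with $(1+\delta)^2<1+\frac1{3q}$, and then the other parameters. After a dilation we may assume that $e(r)\le r^{8/\mu}$ for $r\le1$, and that $\eps_*:=\sup_{B_2}|u-\psi|$ is small in terms of $\eps_0$.

Let $\tilde\nu$ be the positive multiple of $-L_au|_{B_1}$ for which $u-\int|\cdot-Y|^{-p}d\tilde\nu(Y)$ is harmonic in $B_1$. Let $\nu$ be its projection on $\R^d$. Writing $Y=(y,t_Y,0)$, we define on the thin space
\[
F^R:=u-\int_{|y|<R}|\cdot-Y|^{-p}\,d\tilde\nu(Y)\le u .
\]

\step{1} \emph{The induction hypothesis.} We construct radii $r_j\ge\eta_j^{1/2}$ and real holomorphic functions $g_j$ on $\Omega_{r_j}$. With $F_j:=F^{R_j}$ and $\cD_j:=\{(w,t):w\in\Omega_{r_j},\ |t-g_j(w)|<\eta_j^2\}\subset\C^n$, they will satisfy:
\begin{itemize}
\item[(E1)] $\|g_j-g_{j-1}\|_{C^1(\Omega_{r_j})}\le\eps_j^{1/2}$;
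\item[(E2)] $F_j$ extends holomorphically to $\cD_j$, where $|\de_t^qF_j/q!-1|\le\sum_{i\le j}\eps_i^{1/2}$;
\item[(E3)] $|\de_t^iF_j(w,g_j(w))|\le2\eps_j$ for $i<q$, and $\nu\{|y|<R_j\}\le\eps_j$;
\item[(E4)] $|t_Y-g_{j-1}(y)|\le\eps_j^{1/(2q)}$ for all $Y\in\Lambda(u)\cap B_1$ with $|y|<R_j$.
\end{itemize}
We set $f_j(w):=(\de_t^iF_j(w,g_j(w)))_{i\le q-2}$.

Start with $r_0=\frac1{10}$ and $g_{-1}=g_0=0$. We have $\tilde\nu(B_1)\le C\eps_*$ and $\Lambda(u)\subset\{|t|\le\eps_*^{1/q}\}$. By (P3), $F^1-t^q=O(\eps_*)$ on the complex ball of radius $\frac14$. By \eqref{e:cone}, for $Y\in\Lambda(u)$ with $|y|\ge R_0$ the kernel
\[
k_Y(w,t):=\big((w-y)^2+(t-t_Y)^2\big)^{-p/2}
\]
is holomorphic and bounded by $\eta_0^{-C}$ for $w\in\Omega_{r_0}$, $|t|<2\eta_0^2$. Hence (E1)--(E4) hold for $j=0$.

\step{2} \emph{The kernels.} Assume that stage $j$ has been reached. Let $Y$ be as in (E4), and let $(w,t)\in\cD_j$ with $|w|_\beta\le|y|-\eta_{j+1}/2$. Then
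\[
t-t_Y=g_{j-1}(w)-g_{j-1}(y)+O(\eta_j^2),\qquad|w-y|\ge\eta_{j+1}/4\gg\eta_j^2 .
\]
By \eqref{e:cone}, $k_Y$ is holomorphic there and bounded by $\eta_j^{-C}$. The sets $\cD_i$ decrease, so by the earlier stages the same is true on all of $\cD_j$ when $|y|\ge R_j$.

For $|y|<R_j$ define
\[
K_y(w):=\Big(\de_t^i\big((w-y)^2+(t-g_{j-1}(y))^2\big)^{-p/2}\Big|_{t=g_{j-1}(w)}\Big)_{i\le q-2}.
\]
This definition will be retained for $|y|\ge R_{j+1}$, and (T4) follows from \eqref{e:cone}. Let $\eta_j\le\rho\le r_j-3\eta_j$, let $f_j^\rho$ and $\cE_j(\rho)$ be given by \eqref{e:excess}, and put $F:=F^{\rho+\eta_{j+1}}$. By (E1), (E3), (E4) and Cauchy's inequalities,
\begin{gather}
|F-F_j|\le\eta_j^{-C}\eps_j\qquad\text{on }\cD_j\cap\{|w|_\beta<\rho+\eta_{j+1}/2\},\label{e:F1}\\
\big(\de_t^iF(w,g_j(w))\big)_{i\le q-2}=f_j^\rho(w)+O\big(\eps_j^{1+1/(3q)}\big)\qquad\text{on }\Omega_\rho .\label{e:F2}
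\end{gather}

\step{3} \emph{The next radius.} We claim that $\cE_j(\rho)\le\eps_{j+1}$ if $r:=100\rho\le1$ and $e(r)\le\eps_j^2$. Choose $P=r^qP_\ph(\cdot/r)$ with $|u-P|\le2\eps_j^2$ in $B_r$. Its trace is $\tilde\ph^q$, where $\tilde\ph:=r\ph(\cdot/r)$. Since $P$ is harmonic, $\tilde\nu(B_{r/2})\le C\eps_j^2r^p$. By (E4), which applies also to $Y=0$, the points of $\Lambda(u)\cap B_1$ with $|y|<\rho+\eta_{j+1}$ lie in $B_{r/2}$. This bounds the second term of $\cE_j(\rho)$ by $C\eps_j^2$.

Next, $F-\tilde\ph^q$ is the trace of the harmonic function $u-P-\int_{B_{r/2}}|\cdot-Y|^{-p}d\tilde\nu$, plus the integral of $k_Y$ over $B_{r/2}\cap\{|y|\ge\rho+\eta_{j+1}\}$. By (P3) and Step 2,
\[
|F-\tilde\ph^q|\le\eta_j^{-C}\eps_j^2\qquad\text{on }\cD_j\cap\{|w|_\beta<\rho\}.
\]
Since $\kappa$ is small, on this set $|\de_t^{q-1}\tilde\ph^q|\ge|\tilde\ph|$, and $|\de_t^i\tilde\ph^q|\le C|\tilde\ph|^2$ for $i\le q-2$. The first inequality, with (E3) and \eqref{e:F1}, gives $|\tilde\ph|\le\eta_j^{-C}\eps_j$ on the graph of $g_j$. The second then gives $|\de_t^iF|\le\eta_j^{-C}\eps_j^2$ there, for $i\le q-2$. The claim follows from \eqref{e:F2}.

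Let $r_{j+1}$ be the largest number $r_j-i\eta_j$, with $i\ge3$ an integer, such that $\cE_j(r_{j+1})\le\eps_{j+1}$. Let $\bar r_j$ be the largest radius in $(0,1]$ below which $e\le\eps_j^2$. Then $\bar r_j\ge\eta_j^{1/4}$, and $\log(1/\bar r_j)=o(L_j)$ by Corollary \ref{c:flat}. By the claim, $r_{j+1}$ exists and $r_{j+1}\ge\frac12\min\{r_j,\bar r_j/100\}$. This yields (T2) and (T3).

\step{4} \emph{The next graph.} Let $w\in\Omega_{r_{j+1}+\eta_{j+1}/2}$. By (E2), (E3) and \eqref{e:F1}, the function $\de_t^{q-1}F_{j+1}(w,\cdot)$ has exactly one zero $g_{j+1}(w)$ in the disc $|t-g_j(w)|<\eta_j^2/2$. This zero is a real holomorphic function of $w$, and $|g_{j+1}-g_j|\le\eta_j^{-C}\eps_j$. Hence (E1) and (E2) hold at stage $j+1$.

Between the two graphs, $\de_t^{i+1}F_{j+1}=O(\eta_j^{-C}\eps_j)$ for $i\le q-2$. Replacing $g_j$ by $g_{j+1}$ in \eqref{e:F2} therefore costs $\eta_j^{-C}\eps_j^2$. We get $\|f_{j+1}-f_j^{r_{j+1}}\|_{r_{j+1}}\le\eps_{j+2}$, which gives (T1), and (E3) at stage $j+1$.

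Finally, let $Y\in\Lambda(u)\cap B_1$ with $|y|<R_{j+1}$. By (E1) and (E4) it lies in $\cD_j$. Since $q$ is even, Taylor's formula gives
\[
0=u(Y)\ge F_j(Y)\ge\tfrac12|t_Y-g_j(y)|^q-C\eps_j .
\]
This proves (E4) at stage $j+1$.

\step{5} We have built a tower, so $r_\infty:=\inf r_j>0$ by Proposition \ref{p:tower}. By (E3), $\nu\{|y|<r_\infty\}=0$. Hence $u$ is harmonic near $0$, and there the $F_j$ converge with all derivatives to its trace. The $g_j$ converge to a real holomorphic function $g$. By (E2) and (E3), near $0$ the trace of $u$ is $(t-g(y))^q$ times a positive analytic function. Thus (I) holds.
\end{proof}

\section{The dimension of the exceptional set}\label{s:dim}

\begin{proof}[Proof of Theorem \ref{t:crit}]
By Lemma \ref{l:start}, $\lambda=q+\sigma$ is the degree of a two-dimensional solution. If $q=1$, then $\lambda=1+s$ and the statement is contained in \cite{CSS,KRS}. If $q\ge2$, apply Proposition \ref{p:slit} or Proposition \ref{p:even}.
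\end{proof}

It remains to find thick points. The following covering lemma is a variant of those in \cite{FRS,FrSe}.

\begin{lemma}\label{l:gmt}
Every set $E\subset\R^n$ with $\dim_{\cH}E>n-2$ is thick at one of its points.
\end{lemma}

\begin{proof}
Fix $n-2<\gamma<\gamma'<\dim_{\cH}E$. We may assume that $E$ lies in a half-open unit dyadic cube. Let $l(Q)$ be the side of a dyadic cube $Q$. Call $Q$ \emph{light} if $E\cap Q$ is covered by disjoint dyadic subcubes $Q_i$ with $\sum l(Q_i)^\gamma\le\frac12l(Q)^\gamma$, and \emph{heavy} otherwise. Heavy cubes satisfy $\cH^\gamma_\infty(E\cap Q)\ge c\,l(Q)^\gamma$.

Build a tree from the unit cube. The children of a heavy cube are its $2^n$ dyadic children, and those of a light cube form a cover as above. Give a cube $Q$ of the tree the weight $l(Q)^\gamma2^{-nH(Q)}$, where $H(Q)$ counts its heavy strict ancestors. The weights of the children add up to at most that of the parent. Hence every disjoint family in the tree has total weight at most $1$.

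Let $E'$ be the set of $X\in E$ such that, for infinitely many $k$, at most $(\gamma'-\gamma)k/n$ of the dyadic cubes containing $X$ with side in $(2^{-k},1]$ are heavy. For such $X$ and $k$, the first cube $Q\ni X$ of the tree with $l(Q)\le2^{-k}$ has weight at least $l(Q)^{\gamma'}$. The maximal cubes among those obtained with $k\ge k_1$ are disjoint and cover $E'$. Letting $k_1\to\infty$, we get $\cH^{\gamma'}(E')<\infty$. So $E\setminus E'$ is not empty, and $E$ is thick at each of its points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Suppose that $\dim_{\cH}\Sigma(u)>n-2$. By (P5), $E:=\Sigma(u)\cap\Gamma_\lambda(u)$ has dimension greater than $n-2$ for one of countably many values of $\lambda$. By Lemma \ref{l:gmt}, $E$ is thick at some $X_0\in E$, and then so is $\Gamma_\lambda(u)$. By Theorem \ref{t:crit}, $X_0$ is an analytic point, which contradicts $X_0\in\Sigma(u)$.
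\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
No analytic point has a frequency of the form $2m+2s$, which gives the first assertion. At an analytic point, (P4) shows that every blow-up is invariant along the tangent plane of $\Gamma(u)$. It is therefore the normalized multiple of $\psi(\pm\hat t,z)$, where $\hat t$ is the normal coordinate. The sign is irrelevant in case (I). In case (II) it is determined by the side on which $\Lambda(u)$ lies.
\end{proof}

\end{document}
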